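\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{{\bf Example}}
\newtheorem*{remark}{{\bf Remark}}
\newtheorem*{definition}{{\bf Definition}}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bi-Lipschitz embeddability of sub-Riemannian manifolds]{Bi-Lipschitz embeddability of sub-Riemannian manifolds into Euclidean space}
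\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact sub-Riemannian manifolds, with rank allowed to vary, embed bi-Lipschitzly into a Euclidean space. Such an embedding exists exactly when there is one into Hilbert space, and exactly when an explicit bound on Lie brackets holds. For real analytic structures the bound reduces to an algebraic condition on tangent cones. Every compact sub-Riemannian surface embeds.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $(Z,d)$ \emph{embeds} into a normed space with distortion $L$ if there is a map $f$ into that space with
\[
d(p,q)\le |f(p)-f(q)|\le L\,d(p,q)\qquad\text{for all }p,q\in Z .
\]
We study this property for Carnot--Carath\'eodory distances. Throughout, $M$ is a connected smooth $n$-manifold, and $X_1,\dots,X_m$ are smooth vector fields whose brackets of length at most $s$ span every tangent space, where $s\ge2$. The fields need not be independent or of constant rank. The distance $d$ is the infimum of $\int(\sum_j a_j^2)^{1/2}dt$ over curves with velocity $\sum_j a_jX_j$.

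The classical obstruction comes from differentiation. By Pansu's theorem \cite{Pansu}, as Semmes \cite{Semmes} noticed, a nonabelian Carnot group embeds into no Euclidean space; see also Cheeger \cite{Cheeger}. On the positive side, Seo \cite{Seo} embedded the Grushin plane, which is given by $\partial_x$ and $x\partial_y$, and then extracted a general gluing theorem \cite{Seo2}. Wu \cite{Wu} lowered the target to $\R^3$, and Romney and Vellis \cite{RV} found the sharp target for $\partial_x$ and $|x|^\alpha\partial_y$. Grushin spaces of higher dimension were treated by Wu \cite{Wu2} and by Romney \cite{Romney}. Using \cite{EB}, Romney also embedded doubling length spaces whose curvature grows in a controlled way near a singular set that is already known to embed. These results concern particular families or give sufficient conditions. We give a necessary and sufficient condition for all smooth structures.

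Let $\fg=\fg_1\oplus\dots\oplus\fg_s$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$. Extend the generators to a basis $e_1,\dots,e_N$ with $e_j\in\fg_{w_j}$, and declare it orthonormal. The dilation $\delta_r$ acts on $\fg_j$ as $r^j$, and the derivation $D$ acts on $\fg_j$ as $j$. A subspace is \emph{graded} if $D$ preserves it. Let $A\mapsto X_A$ be the linear map sending each bracket of at most $s$ generators to the corresponding bracket of the $X_j$. Put
\[
X_A^r=X_{\delta_rA},\qquad \fh(x,r)=\{A\in\fg: X_A^r(x)=0\}.
\]
For a subspace $\fh$ with orthogonal projection $P_\fh$, and an operator $S$ on $\fg$, let $|S|_\fh$ be the Hilbert--Schmidt norm of $(1-P_\fh)SP_\fh$. For $A\in\fg$ we write $|A|_\fh=|\ad A|_\fh$. Thus $|D|_\fh$ measures how far $\fh$ is from being graded, and $|A|_\fh$ how far $A$ is from normalizing $\fh$.

\begin{theorem}\label{main}
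The following are equivalent.
\begin{enumerate}
\item[(a)] Every compact subset of $(M,d)$ embeds into some Euclidean space.
\item[(b)] Every compact subset of $(M,d)$ embeds into Hilbert space.
\item[(c)] For every compact $E\subset M$ there is $C$ with the following property. Let $x\in E$, $0<r\le\eps\le\frac12$ and $\fh=\fh(x,r)$. If $A\in\fg_1$ and $B\in\fg$ satisfy $|A|,|B|\le1$ and $|D|_\fh,|A|_\fh,|B|_\fh\le\eps$, then
\[
\dist([A,B],\fh)\le
\begin{cases}
C\,(\log 1/\eps)^{-1/2}&\text{always},\\
C\,(\log 1/\eps)^{-1}&\text{if }B\in\fg_1.
\end{cases}
\]
\end{enumerate}
\end{theorem}

Lang and Plaut \cite{LP} asked whether (b) implies (a) for all doubling spaces. A counterexample has recently been announced \cite{OpenAI}. Theorem \ref{main} says that no compact sub-Riemannian manifold is a counterexample.

Call $\fh$ a \emph{limit} if $\fh(x_j,r_j)\to\fh$ for some convergent sequence $x_j$ in $M$ and some $r_j\to0$. Limits are subalgebras. Mohsen \cite{Mohsen} showed that the corresponding homogeneous spaces are the tangent cones of $M$ with moving base point.

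\begin{corollary}\label{analytic}
If $M$ and the $X_j$ are real analytic, then {\rm(a)--(c)} are equivalent to
\begin{enumerate}
\item[(d)] For every graded limit $\fh$, with normalizer $\fn$, the first layer of $\fn/\fh$ is central in $\fn/\fh$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{low}
For smooth structures, {\rm(a)} always holds if $n=2$. If $n=3$, it holds if and only if no graded limit $\fh$ is an ideal with $\fg/\fh$ the Heisenberg algebra.
\end{corollary}

The case $n=2$, together with dilations, contains the theorem of \cite{Seo}. Two new phenomena appear when $n=4$. An almost-Riemannian space can fail to embed although none of its tangent cones is a nonabelian Carnot group (Example \ref{ex1}). Moreover, for smooth structures the tangent cones do not decide the question (Example \ref{ex2}).

The proof of necessity uses square function estimates, in the spirit of Austin, Naor and Tessera \cite{ANT}, Lafforgue and Naor \cite{LN} and Ryoo \cite{Ryoo}. The proof of sufficiency uses Seo's gluing theorem and Assouad's method of colored bump functions \cite{Assouad}. The gradients of our bumps are only square summable over the scales, so each new bump is placed in a direction orthogonal to the earlier gradients. This device goes back to Nash \cite{Nash}, and Tao \cite{Tao} used it for snowflakes of the Heisenberg group.

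\section{Preliminaries}

Fix a compact set $E\subset M$ and a compact neighborhood $E'$ of it. Let $r_*\in(0,1)$ be so small that all constructions at scales $r\le r_*$ take place in $E'$. The constants $c$, $C$ and those implied by $\lesssim$ and $\approx$ depend only on the fields, on $E$, and on the constant in whichever of (b), (c) is being assumed. A family of spaces \emph{embeds uniformly} if its members embed into Euclidean spaces with dimension and distortion bounded by such a constant. We write $A_j$ for the component of $A$ in $\fg_j$, and $\|A\|=\max_j|A_j|^{1/j}$. The distance between subspaces is the distance between their orthogonal projections. Finally, $\nabla f=(X_1f,\dots,X_mf)$.

\medskip
\noindent{\bf Balls and charts}. By \cite{NSW}, $(E,d)$ is doubling, and a curve $\zeta:[0,1]\to E'$ satisfies
\begin{equation}\label{nsw}
d(\zeta(0),\zeta(1))\lesssim\lambda r\quad\text{if }\zeta'=X^r_{A(t)},\ \|A(t)\|\le\lambda,\ \lambda r\le r_* .
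\end{equation}
Fix a Riemannian metric on $M$. A tangent vector at $x$ of length $O(r^{s+1})$ equals $X_A^r(x)$ for some $|A|\lesssim r$. Also $[X_A^r,X_B^r]=X^r_{[A,B]}+O(r^{s+1}|A||B|)$. The bracket of two fields vanishing at $x$ vanishes at $x$, so
\begin{equation}\label{sub}
|A|_{\fh(x,r)}\lesssim r|A|\qquad\text{for }A\in\fh(x,r).
\end{equation}

Suppose that $X_{e_i}(x)$, $i\in I$, is a basis of $T_xM$, and write $X_{e_j}(x)=\sum_{i\in I}c_j^i(x)X_{e_i}(x)$. The projection onto $\fc_I=\operatorname{span}\{e_i:i\in I\}$ along $\fh(x,r)$ has entries
\begin{equation}\label{entries}
c_j^i(x)\,r^{w_j-w_i}.
\end{equation}
We call $I$ \emph{$\Lambda$-adapted} at $(x,r)$ if these are at most $\Lambda$ in absolute value. By Cramer's rule, any $I$ maximizing $|\det(X^r_{e_i}(x))_{i\in I}|$ is $1$-adapted.

\begin{theorem}[{\cite{NSW}; see \cite[Sections 4 and 7.1]{SS}}]\label{chart}
Let $I$ be $\Lambda$-adapted at $(x,r)$, with $x\in E$ and $r\le r_*$. Then $u\mapsto\exp(X_u^r)x$ is a diffeomorphism from $\{u\in\fc_I:|u|<c\}$ onto an open set containing $B(x,c'r)$. In this chart the fields $X_A^r$, $|A|\le1$, have bounded derivatives of each order. The constants depend on $\Lambda$ but not on $x$ or $r$.
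\end{theorem}

\noindent{\bf Approximate solutions}. We use the following form of \L ojasiewicz's inequality.

\begin{theorem}[{\cite[Theorem 6.4]{BM}}]\label{loj}
If $f,g$ are continuous subanalytic functions on a compact subanalytic set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|\le C|f|^\gamma$ for some $C$ and some $\gamma\in(0,1]$.
\end{theorem}

In particular, if a point of a compact semialgebraic set solves a fixed polynomial system up to a small error $\eps$, then it is within $C\eps^\gamma$ of an exact solution. We apply this on products of Grassmannians and balls of $\fg$, and fix one $\gamma$ for the finitely many systems that occur.

\medskip
\noindent{\bf Gluing embeddings}. Part (1) of the next theorem is \cite[Theorem 3.2]{LP}. Part (2) is Seo's theorem \cite{Seo2} in the form of \cite[Theorem 2.2]{Romney}. The Whitney cubes used there can be chosen to lie in the balls used here, by \cite[Lemma 2.5]{Romney}.

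\begin{theorem}[Lang--Plaut, Seo, Romney]\label{glue}
Let $Z$ be a doubling metric space.
\begin{enumerate}
\item If $Z$ is a union of boundedly many uniformly embeddable sets, then $Z$ embeds uniformly.
\item Let $Y\subset Z$ be closed and nonempty. If $Y$ and the balls $B(z,\frac13\dist(z,Y))$, $z\notin Y$, embed uniformly, then $Z$ embeds uniformly.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{stop}
Let $Z\subset E$ be finite, and let $\diam E=\varrho_0\ge\varrho_1\ge\dots\ge\varrho_h=0$ be functions on $Z$, with $h$ bounded. Suppose that the sets $Y\subset Z$ which, for some $j$, satisfy
\begin{equation}\label{between}
\varrho_j(p)\le d(p,q)\le\varrho_{j-1}(p)\qquad\text{for all distinct }p,q\in Y
\end{equation}
embed uniformly. Then $Z$ embeds uniformly.
\end{lemma}

\begin{proof}
We show by downward induction on $j$ that the sets $Z'\subset Z$ with $\diam Z'\le\min_{Z'}\varrho_{j-1}$ embed uniformly. For $j=h$ this is the hypothesis. For $j<h$, run through $Z'$ in order of increasing $\varrho_j$, and keep $z$ if it is at distance at least $\varrho_j(z)$ from all points kept so far. The resulting set $Y$ satisfies \eqref{between}, and $\dist(\cdot,Y)\le\varrho_j$ on $Z'$. On $Z'\cap B(z,\frac13\dist(z,Y))$ we have $\varrho_j\ge\frac23\dist(z,Y)$, which bounds the diameter of this set. So these sets embed uniformly by induction, and Theorem \ref{glue}(2) applies.
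\end{proof}

\noindent{\bf Model spaces}. A \emph{model} is a pair of graded subalgebras $\fh\subset\fn$ of $\fg$ such that $\fh$ has codimension $n$ and $[\fn,\fh]\subset\fh$. Put $\fk=\fn\cap\fh^\perp$ and $\fm=\fn^\perp$. Give $\fk$ the bracket of $\fn/\fh$. Let $K$ be its group, identified with $\fk$ by the exponential map, and let $V_W$ be the left invariant field of $W\in\fk$.

With $G=\exp\fg$ and $H=\exp\fh$, the map $(k,\nu)\mapsto H\exp(k)\exp(\nu)$ identifies $K\times\fm$ with $H\backslash G$. The right action of $G$ defines vector fields $\widehat X_A$ on this space. They are homogeneous under dilations and invariant under left translation by $K$. Hence, in the frame formed by the $V_W$ and the $\partial_\nu$, their coefficients are polynomials in $\nu$ alone, with uniformly bounded coefficients. If $A\in\fg_j$, the component in layer $l$ is homogeneous of weight $l-j$. Moreover,
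\begin{equation}\label{modelfields}
\begin{gathered}
\widehat X_A(k,0)=V_{P_\fk A}+\partial_{P_\fm A},\\
\{A:\widehat X_A(k,\nu)=0\}=e^{-\ad\nu}\fh .
\end{gathered}
\end{equation}
In particular, $A\mapsto\widehat X_A(k,\nu)$ is triangular with respect to the layers, and it is uniformly surjective for bounded $\nu$.

\begin{lemma}\label{model}
There is $c_0\in(0,\frac1{10})$ with the following property. Let $(\fh,\fn)$ be a model, let $x\in E$, and suppose that $r\le\eps$ and $\dist(\fh(x,r),\fh)\le\eps$, where $\eps$ is small. Then $\Omega=\{\|k\|,\|\nu\|<\eps^{-4c_0}\}$ can be identified with an open subset of $M$, with $(0,0)=x$, so that the following hold.
\begin{enumerate}
\item For $|A|\le1$, the coefficients of $X_A^r-\widehat X_A$ in the above frame are $O(\eps^{3/4})$. So are their derivatives of order at most $2s$ along the frame.
\item Let $z=(k,\nu)$ with $\|k\|\le\eps^{-2c_0}$ and $|\nu|\le1$, and let $1\le\lambda\le\eps^{-3c_0}$. Then $B(z,\lambda r)\subset\Omega$, and its points $(k',\nu')$ satisfy $\|k^{-1}k'\|+\|\nu'\|\lesssim\lambda$.
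\item If $z=(k,\nu)$ and $z'=(k',\nu')$ are both as in {\rm(2)} and $W=k^{-1}k'$, then $1+d(z,z')/r\approx1+\|W\|$. If also $|W|\le1$, then $d(z,z')\lesssim r(|W|+|\nu|+|\nu'|)^{1/s}$.
\item If $z=(k,\nu)\in\Omega$, $\lambda=\max(1,\|\nu\|)$ and $\tilde\nu=\delta_{1/\lambda}\nu$, then $\dist(\fh(z,\lambda r),e^{-\ad\tilde\nu}\fh)\lesssim\eps^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be $1$-adapted at $(x,r)$. Let $P$ and $\widehat P$ be the projections onto $\fc_I$ along $\fh(x,r)$ and along $\fh$. Then $|P-\widehat P|\lesssim\eps$, and $\widehat P$ commutes with dilations. So for $\lambda=\eps^{-1/(2s)}$ the projection $\delta_{1/\lambda}P\delta_\lambda$ along $\fh(x,\lambda r)$ is bounded. By Theorem \ref{chart} at scale $\lambda r$, the map $u\mapsto\exp(X^r_u)x$ is a chart on $\|u\|<c\lambda$.

Put $U=X_u^r$. The differential of the chart at $u$ sends $v$ to
\[
(e^U)_*\int_0^1\big((e^{tU})^*X_v^r\big)(x)\,dt .
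\]
Taylor's formula in $t$ gives
\[
\big((e^{tU})^*X_A^r\big)(x)=X^r_{e^{t\ad u}A}(x)+O\big(r^{s+1}(1+|u|)^C\big),
\]
and the $u$-derivatives of the remainder obey the same bound. Thus the coordinate expression $v(u)$ of $X_A^r$ solves
\[
\Big(P\int_0^1e^{t\ad u}\,dt+R_1(u)\Big)v=Pe^{\ad u}A+R_2(u),
\]
where $R_1$, $R_2$ and their derivatives are $O(r(1+|u|)^C)$. In the chart $u\mapsto H\exp u$, the field $\widehat X_A$ solves the same equation with $\widehat P$ in place of $P$ and with no remainders. The operator $\widehat P\int_0^1e^{t\ad u}dt$ is unipotent on $\fc_I$, so its inverse is a polynomial in $u$ with bounded coefficients. Hence the two fields, and their derivatives of order at most $2s$, differ by $O(\eps(1+|u|)^C)$ as long as this quantity is small. The change of coordinates between $u$ and $(k,\nu)$ is homogeneous and triangular, hence polynomial with bounded coefficients in both directions. So (1) holds if $c_0$ is small enough.

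For (2), use $(\delta_{1/\lambda}(k^{-1}k'),\delta_{1/\lambda}\nu')$ as coordinates, with $\lambda\ge2$. On the unit box of these coordinates the fields $\lambda rX_j$ are bounded, by (1), homogeneity and left invariance. A horizontal curve from $z$ therefore needs length $\gtrsim\lambda r$ to leave the box. Replacing $\lambda$ by $C\lambda$ gives (2).

For (3), the curve $(k\exp(tW),0)$ has velocity $X^r_{W+A'}$ with $|A'|\lesssim\eps^{3/4}|W|\lesssim1$. The curve $(k,t\nu)$ has velocity $X^r_{A'}$ with $|A'|\lesssim|\nu|$. So \eqref{nsw} gives the upper bounds for $d$, and (2) gives the lower bound.

For (4), dilate the frame by $\lambda$. The map $A\mapsto\widehat X_{\delta_\lambda A}(k,\nu)$ becomes $A\mapsto\widehat X_A(0,\tilde\nu)$, which is uniformly surjective with kernel $e^{-\ad\tilde\nu}\fh$. The error in (1) becomes $O(\lambda^s\eps^{3/4})=O(\eps^{1/2})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

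Clearly (a) implies (b). We first deduce (c) from (b). The remaining subsections construct an embedding of $E$ from (c).

\subsection{Necessity of the bracket condition}

\begin{lemma}\label{group}
Let $K$ be the group of a model and let $R$ be large. Let $f:\{\|k\|\le R\}\to\ell^2$ be continuous, with $1+|f(k)-f(k')|\approx1+\|k^{-1}k'\|$. If $A\in\fk_1$, $B\in\fk$ and $|A|,|B|\le1$, then their bracket in $\fk$ satisfies $|[A,B]|\lesssim(\log R)^{-1/2}$. If also $B\in\fk_1$, then $|[A,B]|\lesssim(\log R)^{-1}$.
\end{lemma}

\begin{proof}
Put $\eta=|[A,B]|$ and assume that $\eta>0$. Convolve $f$ on the right with a bump function at unit scale, and subtract a constant. We may then assume that $f$ is smooth, that its left invariant first derivatives are bounded, and that $f(0)=0$. Let $v$ be $f$ times a smooth cutoff at scale $cR$. Normalize Haar measure so that $\{\|k\|\le R\}$ has measure one, and let $\pi$ be the right regular representation on $L^2(K;\ell^2)$. Then $\|V_Av\|_2\lesssim1$, and
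\begin{equation}\label{rep}
\begin{aligned}
\|\pi(g)v-v\|_2&\lesssim\|g\|&&\text{for all }g,\\
\|\pi(g)v-v\|_2&\gtrsim\|g\|&&\text{for }C\le\|g\|\le cR .
\end{aligned}
\end{equation}

For the first assertion we may take $B\in\fk_w$ homogeneous. Put $g_t=\exp(-tA)\exp(B)\exp(tA)$ and
\[
\phi(t)=\|g_t\|=\max_{l}\big(t^l|(\ad A)^lB|/l!\big)^{1/(w+l)}\qquad(t\ge0).
\]
Then $\phi(0)\le1$, $\phi(t)\ge(t\eta)^{1/(w+1)}$, and $\phi(ht)\le h^{1-1/s}\phi(t)$ for $h\ge1$. Given $\Lambda>1$, choose $t_0$ with $\phi(t_0)=\Lambda$, so that $t_0\le\Lambda^s/\eta$. For dyadic $\lambda\ge1$ let $S=\pi(\exp\lambda^wB)$, $U=\pi(\exp\lambda t_0A)$ and $v_l=(S-1)U^lv$. Then $\|v_l\|_2=\|\pi(\delta_\lambda g_{lt_0})v-v\|_2$. If $C\le\lambda\Lambda\le cR$, then \eqref{rep} gives
\[
\|v_h-hv_1+(h-1)v_0\|_2\ge\lambda\big(ch\Lambda-Ch^{1-1/s}\Lambda-Ch\big)\ge\lambda ,
\]
once the integer $h$ and then $\Lambda$ are fixed large enough. The polynomial $U^h-hU+h-1$ is divisible by $(U-1)^2$. Hence $\|(U-1)^2v\|_2\gtrsim\lambda$ for at least $c\log R$ values of $\lambda$. On the other hand, the spectral theorem gives
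\[
\sum_{\lambda\in2^{\mathbb Z}}(\lambda t_0)^{-2}\,\|(\pi(\exp\lambda t_0A)-1)^2v\|_2^2\lesssim\|V_Av\|_2^2\lesssim1 .
\]
So $\log R\lesssim t_0^2\lesssim\eta^{-2}$.

Now let $B\in\fk_1$. We may assume that $\eta\ge1/R$. Let $\Gamma$ be the free nilpotent Lie group of step $s$ with generating left invariant fields $\tilde A,\tilde B$. Pull $f$ back by the homomorphism $\Gamma\to K$ that sends these to $A,B$. Define $v$ and $\pi$ as before, now on $\Gamma$. Put $\Delta=-\tilde A^2-\tilde B^2$ and $\tilde Z=[\tilde A,\tilde B]$. Then $\langle\Delta v,v\rangle\lesssim1$. Folland's estimate \cite{Folland}, namely that second order horizontal derivatives are bounded in $L^2(\Gamma)$ by $\Delta$, gives $\|\tilde Zu\|_2\lesssim\|\Delta u\|_2$. Split $v$ at the point $1/t$ of the spectrum of $\Delta$. If $\omega$ is the spectral measure of $v$, we obtain
\[
\sum_{t\in4^{\mathbb Z}}\frac{\|\pi(\exp t\tilde Z)v-v\|_2^2}{t}
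\lesssim\int\sum_{t\in4^{\mathbb Z}}\min(t\xi^2,t^{-1})\,d\omega(\xi)\lesssim\int\xi\,d\omega(\xi)\lesssim1 .
\]
The image of $\exp t\tilde Z$ in $K$ has norm $(t\eta)^{1/2}$. So each term with $CR\le t\le cR^2$ is $\gtrsim\eta$, and $\eta\log R\lesssim1$.
\end{proof}

\begin{proof}[Proof that {\rm(b)} implies {\rm(c)}]
Let $F$ embed $E'$ into $\ell^2$, and let $x,r,\eps,A,B$ be as in (c). We may assume that $\eps$ is small. By \eqref{sub} and Theorem \ref{loj}, the triple $(\fh(x,r),A,B)$ is within $\eps'=C\eps^\gamma$ of a triple $(\fh,A',B')$ in which $\fh$ is a graded subalgebra normalized by $A'$ and $B'$. Here $|A'|,|B'|\le1$, $A'\in\fg_1$, and $B'\in\fg_1$ if $B\in\fg_1$. Let $\fn$ be the normalizer of $\fh$. By Lemma \ref{model}(3), the map $f(k)=F(k,0)/r$ satisfies the hypothesis of Lemma \ref{group} with $R=(\eps')^{-c_0}$. That lemma bounds $\dist([A',B'],\fh)$, which differs from $\dist([A,B],\fh(x,r))$ by $O(\eps^\gamma)$.
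\end{proof}

\subsection{Reduction to a single type of scale}

From now on we assume (c). By the Arzel\`a--Ascoli theorem it suffices to embed the finite subsets of $E$ uniformly.

Fix $p\in E$ and $I$. By \eqref{entries}, the scales $r\le r_*$ at which $I$ is $1$-adapted at $p$ form an interval, possibly empty. Call its endpoints $a(p)\ge0$ and $b(p)$, and put
\[
\theta(p,r)=\frac{a(p)}r+\frac r{b(p)} .
\]
On this interval, the entries \eqref{entries} with $w_j<w_i$ are at most $a(p)/r$, and those with $w_j>w_i$ are at most $r/b(p)$. Let $\fh_p$ be the graded subspace spanned by the vectors $e_j-\sum_{w_i=w_j}c_j^i(p)e_i$, $j\notin I$. Then
\begin{equation}\label{hp}
\dist(\fh(p,r),\fh_p)\lesssim\theta(p,r).
\end{equation}
Let $\sigma_1(p)^2\ge\dots\ge\sigma_N(p)^2$ be the eigenvalues of the quadratic form $A\mapsto|A|_{\fh_p}^2$, and put $\sigma_0=1$ and $\sigma_{N+1}=0$. Since $\fh_p$ is graded, the layers are orthogonal for this form, so the eigenvectors can be taken homogeneous.

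Put $\alpha_\ell=(\gamma/20s)^{N+1-\ell}$. Let $\theta_0$ be a small constant, which will be chosen last. The implied constants in the proof of Proposition \ref{onetype} do not depend on it.

\begin{definition}
Let $0\le\ell\le N$. A scale $r$ has \emph{type} $(I,\ell)$ at $p$ if $I$ is $1$-adapted at $(p,r)$, $r\le r_*$, and $\theta=\theta(p,r)$ satisfies
\[
\theta\le\theta_0,\qquad \sigma_\ell(p)\ge\theta^{\alpha_\ell},\qquad\sigma_{\ell+1}(p)\le\theta^{\alpha_{\ell+1}} .
\]
\end{definition}

\begin{proposition}\label{onetype}
Let $Y\subset E$ be finite and fix $(I,\ell)$. Suppose that for each $p\in Y$ the numbers $d(p,q)$, $q\in Y\setminus\{p\}$, lie in an interval of scales of type $(I,\ell)$ at $p$. Then $Y$ embeds uniformly.
\end{proposition}

\begin{proof}[Proof that {\rm(c)} implies {\rm(a)}, given the proposition]
An adapted scale with $\theta\le\theta_0$ has a type: take the largest $\ell$ with $\sigma_\ell\ge\theta^{\alpha_\ell}$. Since $\theta$ is convex in $\log r$, the scales of a given type at $p$ form at most two intervals. The scales in $(0,\diam E]$ with no type lie in boundedly many \emph{short} intervals, meaning that the ratio of the endpoints is bounded. So for each $p$ we can cut $(0,\diam E]$ at points $\varrho_j(p)$ into boundedly many intervals, each labeled either as short or by a type.

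Let $Z\subset E$ be finite. By Theorem \ref{glue}(1), we may assume that all points of $Z$ have the same sequence of labels. Let $Y\subset Z$ satisfy \eqref{between}. If the $j$th label is a type, the proposition applies. If it is short, all distances in $Y$ are comparable, so $Y$ has bounded cardinality and embeds uniformly. Lemma \ref{stop} completes the proof.
\end{proof}

We now fix $Y$ as in the proposition, with at least two points. From here on, scales $r,r'$ are powers of $2$. Call $p\in Y$ \emph{active} at $r$ if
\[
\dist(p,Y\setminus\{p\})\le r\le2\diam Y,
\]
and let $Y_r$ be the set of such points. If $p\in Y_r$, then $r$ is within a factor $4$ of a scale of type $(I,\ell)$ at $p$. So the inequalities defining the type hold at $(p,r)$ up to constants.

Choose $x_0\in Y$ for which $b=b(x_0)$ is largest. Then $\diam Y\le2\theta_0b$. By Theorem \ref{chart} at $(x_0,b)$, the functions $c_j^ib^{w_j-w_i}$ are bounded and $C/b$-Lipschitz on $B(x_0,cb)$. It follows that $b(p)\approx b$ on $Y$, and we replace $b(p)$ by $b$ in the definition of $\theta$. It also follows that
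\begin{equation}\label{lip}
\dist(\fh_p,\fh_x)+|\sigma_\ell(p)-\sigma_\ell(x)|\lesssim d(p,x)/b\qquad(p,x\in Y).
\end{equation}
Since $\sigma_\ell(p)\gtrsim(\diam Y/b)^{1/2}$, all the numbers $\sigma_\ell(p)$ are comparable to one number $\sigma\lesssim1$. Put
\[
\tau(p,r)=\theta(p,r)^{\gamma\alpha_{\ell+1}/2}.
\]
For $p\in Y_r$, the number $\tau=\tau(p,r)$ is as small as we please if $\theta_0$ is small. The choice of the $\alpha_\ell$ gives
\begin{equation}\label{tau}
\begin{gathered}
\theta(p,r)+\sigma_{\ell+1}(p)\lesssim\tau^2,\qquad\sigma^{-s}\lesssim\tau^{-1/10},\\
\tau(p,r')\le(r'/r)^{1/2}\tau\quad\text{for }r'\ge r .
\end{gathered}
\end{equation}

Let $\fn_p$ be the graded span of the eigenvectors belonging to $\sigma_{\ell+1}(p),\dots,\sigma_N(p)$. Then
\begin{equation}\label{gap}
|A|_{\fh_p}\le\sigma_{\ell+1}(p)|A|\ \ (A\in\fn_p),\qquad |A|_{\fh_p}\gtrsim\sigma\dist(A,\fn_p)\ \ (A\in\fg).
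\end{equation}
For graded subspaces $\fh,\fn$, let $\eta(\fh,\fn)$ be the least $\eta\ge0$ such that, for all $A\in\fn\cap\fg_1$ and $B\in\fn$ of length at most one, $\dist([A,B],\fh)$ is at most $\eta$, and is at most $\eta^2$ when $B\in\fg_1$. Put $\eta(p)=\eta(\fh_p,\fn_p)$. Suppose that $\fh',\fn'$ are graded, $\dist(\fh',\fh)\le\eps\le1$, and each unit vector of $\fn'$ is within $\eps$ of $\fn$. Then
\begin{equation}\label{etastable}
\eta(\fh',\fn')\lesssim\eta(\fh,\fn)+\eps^{1/2}.
\end{equation}
Finally, put $R(x,r)=r\,\tau(x,r)^{-c_0}$.

\begin{lemma}\label{basic}
Let $p\in Y$ and $x\in Y_r$.
\begin{enumerate}
\item $\eta(p)$ is small if $\theta_0$ is, and for each fixed $c>0$ we have $\sum_{r':\,p\in Y_{r'}}\big(\eta(p)^2+\tau(p,r')^c\big)\lesssim1$.
\item If $d(x,p)\lesssim R(x,r)$, then $\eta(x)\lesssim\eta(p)+\tau(x,r)^{1/2}$.
\item There is a model $(\fh,\fn)$ within $C\tau(x,r)$ of $(\fh_x,\fn_x)$.
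\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\theta_p$ be the least value of $\theta(p,r')$ over the active scales. By \eqref{hp} and \eqref{gap}, condition (c) applies at the minimizing scale to vectors of $\fn_p$, with $\eps=C\theta_p^{\alpha_{\ell+1}}$. It gives $\eta(p)^2\lesssim1/\log(1/\theta_p)$. At each active scale, one of $a(p)/r'$ and $r'/b$ lies in $[\theta_p/2,1]$. So there are $O(\log1/\theta_p)$ active scales. The sum of $\tau^c$ is bounded by two geometric series.

(2) Write $\tau=\tau(x,r)$. We have $d(x,p)/b\lesssim\tau^{2-c_0}$. By \eqref{lip}, \eqref{tau} and \eqref{gap}, each unit vector of $\fn_x$ is within $C\tau^{2-c_0}/\sigma\lesssim\tau$ of $\fn_p$. Apply \eqref{etastable}.

(3) Write $\theta=\theta(x,r)$ and $\sigma'=\sigma_{\ell+1}(x)$. By \eqref{sub}, \eqref{hp} and \eqref{gap}, unit vectors of $\fh_x$ are within $C\theta/\sigma$ of $\fn_x$. The inclusion $[\fn_x,\fh_x]\subset\fh_x$ holds up to an error $\sigma'$. Since $|[A,B]|_{\fh_x}\lesssim|A|_{\fh_x}|B|+|A||B|_{\fh_x}$, the inclusion $[\fn_x,\fn_x]\subset\fn_x$ holds up to an error $C\sigma'/\sigma$. Thus $(\fh_x,\fn_x)$ satisfies the equations defining a model up to $O(\theta^{\alpha_{\ell+1}-\alpha_\ell})=O(\theta^{\alpha_{\ell+1}/2})$. Apply Theorem \ref{loj}.
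\end{proof}

\subsection{A Whitney cover at each scale}

Let $Y_r\neq\emptyset$. We cover $Y_r$ by balls much larger than $r$, on each of which a single model is accurate. The function
\[
\widetilde R_r(z)=\max_{x\in Y_r}\big(R(x,r)-\tfrac1{100}d(z,x)\big)
\]
is $\frac1{100}$-Lipschitz, and $\widetilde R_r\ge R(\cdot,r)$ on $Y_r$. Run through $Y_r$ in order of decreasing $\widetilde R_r$. Whenever a point $z_Q$ is not yet covered, select the ball $Q=B(z_Q,R_Q)$ with $R_Q=\widetilde R_r(z_Q)$. The selected balls cover $Y_r$, and the balls $\frac12Q$ are disjoint. If $5Q$ meets $5Q'$, then $R_Q\approx R_{Q'}$. By doubling, we can color the balls with boundedly many colors so that the dilates $5Q$ of one color are disjoint.

Let $x_Q\in Y_r$ attain the maximum in $\widetilde R_r(z_Q)$. Then
\begin{equation}\label{inball}
R_Q\le R(x_Q,r),\qquad 5Q\subset B(x_Q,105R(x_Q,r)).
\end{equation}
Put
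\[
\tau_Q=\tau(x_Q,r),\qquad \psi_Q=\eta(x_Q)+(r/R_Q)^{1/2}.
\]
Then $\tau_Q^{c_0/2}\le\psi_Q\le1$, and $r/\psi_Q$ is a small multiple of $R_Q$.

Attach to $Q$ the model given by Lemma \ref{basic}(3) at $x_Q$, and the coordinates $(k,\nu)$ given by Lemma \ref{model} with $\eps=C\tau_Q$. These coordinates cover $5Q$, where $\|k\|+\|\nu\|\lesssim\tau_Q^{-c_0}$. By \eqref{etastable}, the model satisfies $\eta(\fh,\fn)\lesssim\psi_Q$. Note that $5Q\subset B(x_0,cb)$. For $z$ in the latter ball put
\[
\mu(z,r)=\max_{w_j<w_i}|c_j^i(z)|\,r^{w_j-w_i},
\]
with $\max\emptyset=0$. This quantity is nonincreasing in $r$.

\begin{lemma}\label{whitney}
Let $Q$ be a ball at scale $r$.
\begin{enumerate}
\item If $p\in Y_r\cap5Q$, then $\tau_Q\lesssim\tau(p,r)$ and $\psi_Q\lesssim\eta(p)+\tau(p,r)^{c_0/2}$.
\item If $Q'$ is a ball at a scale $r'\ge2r$ and $5Q'$ meets $5Q$, then $\psi_{Q'}\lesssim(r'/r)^{1/8}\psi_Q$.
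\item For $z=(k,\nu)\in5Q$ we have $\min(1,|\nu|)\lesssim\sigma^{-s}(\mu(z,r)+\tau_Q^{1/2})$. If $\nu=0$, then $\mu(z,r)\lesssim\tau_Q^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $R(p,r)\le\widetilde R_r(p)\le2R_Q\le2R(x_Q,r)$. Hence $\tau_Q\lesssim\tau(p,r)$ and $r/R_Q\lesssim\tau(p,r)^{c_0}$. Now use Lemma \ref{basic}(2) and \eqref{inball}.

(2) Put $t=r'/r$ and take $z\in5Q\cap5Q'$. The point $x_Q$ is active at $r'$, and $R(x_Q,r')\ge t^{3/4}R(x_Q,r)$ by \eqref{tau}. So
\[
2R_{Q'}\ge\widetilde R_{r'}(z)\ge(t^{3/4}-1.05)R(x_Q,r)\gtrsim t^{3/4}R(x_Q,r).
\]
Thus $r'/R_{Q'}\lesssim t^{1/4}r/R_Q$ and $d(x_Q,x_{Q'})\lesssim R(x_{Q'},r')$. Lemma \ref{basic}(2) gives $\eta(x_{Q'})\lesssim\eta(x_Q)+(r'/R_{Q'})^{1/2}$, and (2) follows.

(3) If $\nu=0$, Lemma \ref{model}(4) puts $\fh(z,r)$ within $C\tau_Q^{1/2}$ of $\fh_{x_Q}$. The projection onto $\fc_I$ along $\fh_{x_Q}$ is bounded and preserves the layers, which gives the second assertion.

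For the first, put $\mu_*=\mu(z,r)+\tau_Q^{1/2}$ and assume, as we may, that $\mu_*\le1$. Let $\lambda$ and $\tilde\nu$ be as in Lemma \ref{model}(4). At $(z,\lambda r)$, the entries \eqref{entries} with $w_j>w_i$ are $O(\lambda r/b)=O(\tau_Q)$, and those with $w_j<w_i$ are at most $\mu(z,r)$. So $\fh(z,\lambda r)$ is within $C\mu_*$ of a graded subspace, and hence so is $e^{-\ad\tilde\nu}\fh$. Since $\tilde\nu$ is bounded, $|e^{\ad\tilde\nu}De^{-\ad\tilde\nu}|_\fh\lesssim\mu_*$. Now
\[
e^{\ad\tilde\nu}De^{-\ad\tilde\nu}=D-\ad W,\qquad W=\sum_{l\ge0}\frac{(\ad\tilde\nu)^lD\tilde\nu}{(l+1)!}.
\]
As $\fh$ is graded, $|W_j|_\fh\lesssim\mu_*$ for each $j$. Moreover, $W_j=j\tilde\nu_j+O(\sum_{i<j}|\tilde\nu_i|)$. By \eqref{gap}, and because $\tau_Q$ is much smaller than $\sigma$, we have $|A|_\fh\gtrsim\sigma|A|$ for $A\in\fm$. Hence $\sigma|\tilde\nu_j|\lesssim\mu_*+\sum_{i<j}|\tilde\nu_i|$. Induction on $j$ gives $|\tilde\nu|\lesssim\sigma^{-s}\mu_*$. Finally, $|\tilde\nu|\ge\min(1,|\nu|)$.
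\end{proof}

For $p\in Y_r$ we have $\mu(p,r)\le\theta(p,r)$. So parts (1) and (3), with \eqref{tau}, give
\begin{equation}\label{near}
|\nu(p)|\lesssim\tau(p,r)^{2/5}\qquad(p\in Y_r\cap5Q).
\end{equation}

\subsection{Bump functions on tubes}

Fix $Q$ at scale $r$, and write $\psi=\psi_Q$. Let $d_\psi$ be the left invariant Riemannian distance on $K$ given by
\[
|W|_\psi^2=\psi^2|W_1|^2+|W-W_1|^2 .
\]
Since $\eta(\fh,\fn)\lesssim\psi$, the structure constants of $\fk$ in a $|\cdot|_\psi$-orthonormal basis are bounded. Therefore, on $d_\psi$-balls of bounded radius, $d_\psi(0,W)\approx|W|_\psi$, the group law has bounded coefficients, and $d_\psi$ is uniformly doubling.

Fix a small constant $\beta$ and a large constant $C_1$, to be specified in Section \ref{lower}. Choose a maximal $\beta$-separated set $\{k_T\}$ in $(K,d_\psi)$. Color it with boundedly many colors so that points of one color are more than $C_1$ apart. Let $\varphi_T:K\to[0,1]$ equal $1$ where $d_\psi(k_T,\cdot)\le\beta$, vanish where $d_\psi(k_T,\cdot)\ge2\beta$, and have bounded derivatives along $|\cdot|_\psi$-unit left invariant fields. Let $\chi:\fm\to[0,1]$ be a smooth cutoff, equal to $1$ for $|\nu|\le\frac12$ and to $0$ for $|\nu|\ge1$. Define the \emph{tube} $T$, its center and its bump function by
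\[
T=\{d_\psi(k_T,k)\le2\beta,\ |\nu|\le1\},\qquad x_T=(k_T,0),\qquad f_T=\varphi_T(k)\chi(\nu).
\]
We keep only the tubes that meet $Q$. By Lemma \ref{model}(3) they have diameter $O(r/\psi)$, so they lie in $2Q$. Extended by zero, $f_T$ is smooth on $M$.

Let $\bar e_j=P_\fk e_j\in\fk_1$ for $j\le m$, and put
\[
g_T=\big(\chi(\nu)V_{\bar e_j}\varphi_T(k)\big)_{j=1}^m .
\]
For $|\nu|\le1$, the field $\widehat X_{e_j}$ is the sum of $V_{\bar e_j}$, of fields $V_W$ with coefficients $O(|\nu|)$, and of fields $\partial_\nu$ with bounded coefficients. We also know that $|\bar e_j|_\psi\le\psi$, and that $|\nu|\ge\frac12$ wherever $\partial_\nu\chi\ne0$. The components of $g_T/\psi$ have the same product form and derivative bounds as $f_T$. So Lemma \ref{model}(1) gives, on $T$ and for $0\le l\le2s$,
\begin{gather}
r^l|X_{j_1}\cdots X_{j_l}f_T|\lesssim1,\qquad r^l|X_{j_1}\cdots X_{j_l}g_T|\lesssim\psi,\label{b1}\\
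|r\nabla f_T-g_T|\lesssim|\nu|+\tau_Q^{1/2},\label{b2}\\
r|\nabla g_T|\lesssim\psi(\psi+|\nu|).\label{b3}
\end{gather}

\subsection{The Lipschitz bound}

Fix a large integer $J$. The \emph{class} of a tube consists of its color, the color of its ball, and the residue of $\log_2r$ modulo $J$. Tubes of the same class and scale are disjoint. For each class we define a map
\[
F=\sum_rF_r:M\to\R^{m+1},\qquad F_r=\sum_{T\text{ at scale }r}r\,f_T\,\xi_T ,
\]
where $T$ runs over the class and the $\xi_T$ are unit vectors. The sum is finite. Let $\Xi_r=\sum_T\xi_T\otimes g_T$ be the corresponding function with values in $(m+1)\times m$ matrices. Subscripts such as $>r$ denote partial sums over scales. We choose the $\xi_T$ inductively, from large scales to small, so that
\begin{equation}\label{orth}
\xi_T\text{ is orthogonal to the $m$ columns of }\Xi_{>r}(x_T).
\end{equation}

\begin{lemma}\label{osc}
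If $T$ is a tube of $Q$ at scale $r$ and $p\in T$, then $|\Xi_{>r}(p)-\Xi_{>r}(x_T)|\lesssim\psi_Q$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_Q$ and $p=(k_T\exp(A)\exp(W),\nu)$, where $A\in\fk_1$, $|A|\lesssim1/\psi$ and $|W|\lesssim1$. The curve $\zeta(t)=(k_T\exp(tA),0)$, $0\le t\le1$, starts at $x_T$. By \eqref{modelfields} and Lemma \ref{model}(1), its velocity is $X^r_{A+A'(t)}$ with $|A'(t)|\lesssim\tau_Q^{3/4}/\psi\lesssim1$. By Lemma \ref{model}(3), a horizontal curve of length $O(r)$ joins $\zeta(1)$ to $p$. Both curves lie in $2Q$.

Suppose that one of the curves meets a tube $T'$ of a ball $Q'$ at a scale $r'>r$. Then $\psi'=\psi_{Q'}\lesssim(r'/r)^{1/8}\psi$ by Lemma \ref{whitney}(2). At a point $z\in T'$ on $\zeta$ we have $\mu(z,r')\le\mu(z,r)\lesssim\tau_Q^{1/2}$. By Lemma \ref{whitney}(3) and \eqref{tau}, its normal coordinate in the chart of $Q'$ satisfies
\[
|\nu'|\lesssim\tau_Q^{2/5}+\tau_{Q'}^{2/5}\le\psi+\psi' .
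\]
So \eqref{b3} and \eqref{b1} bound the derivative of $g_{T'}$ along $\zeta$ by a constant times
\[
\frac1\psi\cdot\frac r{r'}\,\psi'(\psi'+\psi)+\frac r{r'}\,\psi'\lesssim\psi\Big(\frac r{r'}\Big)^{3/4}.
\]
By \eqref{b1}, the same bound holds along the second curve, parametrized on $[0,1]$. The tubes at scale $r'$ are disjoint, so $|\Xi_{r'}(p)-\Xi_{r'}(x_T)|\lesssim\psi(r/r')^{3/4}$. Sum over $r'$.
\end{proof}

\begin{lemma}\label{upper}
If $p\in Y_r$, then $|\nabla F_{\ge r}(p)|\lesssim1$ and $|\nabla F_{>r}(p)|\lesssim1$. The map $F$ is $C$-Lipschitz on $Y$. The constants do not depend on $J$.
\end{lemma}

\begin{proof}
Suppose that $p$ lies in a tube $T$ of the class, belonging to a ball $Q$ at scale $r$. By \eqref{orth}, Lemma \ref{osc} and \eqref{b1}, in the Hilbert--Schmidt norm,
\begin{align*}
|\Xi_{\ge r}(p)|^2&=|\Xi_{>r}(p)|^2+2\big\langle\Xi_{>r}(p)-\Xi_{>r}(x_T),\,\xi_T\otimes g_T(p)\big\rangle+|g_T(p)|^2\\
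&\le|\Xi_{>r}(p)|^2+C\psi_Q^2 .
\end{align*}
If $p$ lies in no such tube, then $\Xi_r(p)=0$. The point $p$ is also active at every larger scale that carries tubes. Iterating, and using Lemmas \ref{whitney}(1) and \ref{basic}(1), we get $|\Xi_{\ge r}(p)|\lesssim1$. By \eqref{b2} and \eqref{near},
\[
|\nabla F_{\ge r}(p)-\Xi_{\ge r}(p)|\lesssim\sum_{r':\,p\in Y_{r'}}\tau(p,r')^{2/5}\lesssim1 .
\]
This proves the first bound. The second is the first at scale $2r$, unless $F_{>r}=0$.

Given distinct $p,q\in Y$, choose $r$ with $d(p,q)\le r<2d(p,q)$. Both points are active at $r$. We have $|F_{<r}|\lesssim r$ everywhere. By \eqref{b1}, the second horizontal derivatives of $F_{\ge r}$ are $O(1/r)$ everywhere. So $|\nabla F_{\ge r}|\lesssim1$ on $B(p,2r)$, and $|F(p)-F(q)|\lesssim r$.
\end{proof}

\subsection{The co-Lipschitz bound}\label{lower}

The maps $F$ are designed to vary slowly in horizontal directions, so we need one more map. In the chart of Theorem \ref{chart} at $(x_0,b)$, let $\Pi$ be $b$ times the first layer of the coordinate $u$. Its horizontal derivatives of order $l$ are $O(b^{1-l})$ on $B(x_0,cb)$. In particular, $\Pi$ is $C$-Lipschitz on $Y$. Since $\diam Y\le2\theta_0b$,
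\[
X_A\Pi(p)=A+O(\theta_0|A|)\qquad(p\in Y,\ A\in\fc_I\cap\fg_1).
\]

\begin{proof}[Proof of Proposition \ref{onetype}]
We show that $\Pi$ and the maps $F$, one for each class, together form a co-Lipschitz map on $Y$. Let $p,q\in Y$ with $d(p,q)\le r<2d(p,q)$. As $\theta(p,r)$ is small, $I$ is $1$-adapted at $(p,Cr)$. By Theorem \ref{chart}, $q=\exp(X_u^r)p$ for some $u\in\fc_I$ with $|u|\lesssim1$. Suppose that $f$ is smooth and $r^l|X_{j_1}\cdots X_{j_l}f|\le\omega$ on $B(p,Cr)$ for $2\le l\le2s$. Taylor's formula along the flow of $X_u^r$ gives
\begin{equation}\label{taylor}
f(q)-f(p)=rX_{u_1}f(p)+O(\omega).
\end{equation}
In particular, $\Pi(q)-\Pi(p)=ru_1+O(\theta_0r)$. Fix a small constant $\beta'$. If $|u_1|\ge\beta'$ and $\theta_0$ is small, then $|\Pi(q)-\Pi(p)|\ge\beta'r/2$.

Suppose instead that $|u_1|<\beta'$. Choose a ball $Q$ at scale $r$ containing $p$. Then $q\in2Q$. Write $p=(k,\nu)$, $q=(k',\nu')$ and $W=k^{-1}k'$. By \eqref{near}, $\nu$ and $\nu'$ are small. So Lemma \ref{model}(3) gives $|W|\approx1$. The first layer $k_1$ of the coordinate $k$ satisfies $\widehat X_{e_j}k_1=\bar e_j$, which is constant. By Lemma \ref{model}(1) and (2), we may apply \eqref{taylor} to $k_1$ with $\omega=C\tau_Q^{3/4}$. This gives $|W_1|\lesssim\beta'+\tau_Q^{3/4}$. Hence, for all small $\beta'$ and $\theta_0$, we have $|W|_{\psi_Q}\approx1$ and
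\[
c_2\le d_{\psi_Q}(k,k')\le C_2 .
\]
The constants $c_2$ and $C_2$ do not depend on the construction of the tubes. We now specify $\beta=\min(1,c_2/4)$ and $C_1=C_2+5$.

Let $T$ be a tube of $Q$ with $d_{\psi_Q}(k_T,k)\le\beta$, and let $F$ be the map of its class. Then $f_T(p)=1$ and $f_T(q)=0$. No other tube of this class and scale contains $p$ or $q$. Thus $|F_r(p)-F_r(q)|=r$. The smaller scales of the class contribute $O(2^{-J}r)$ to $F(p)-F(q)$. By \eqref{b1}, we may apply \eqref{taylor} to $F_{>r}$ with $\omega=C2^{-J}r$. With Lemma \ref{upper}, this gives
\[
|F_{>r}(p)-F_{>r}(q)|\lesssim(\beta'+2^{-J})r .
\]
Choose $\beta'$ small and $J$ large, and then $\theta_0$ small. We obtain $|F(p)-F(q)|\ge r/2$. The number of classes is bounded, so the proposition follows. This completes the proof of Theorem \ref{main}.
\end{proof}

\section{Proofs of the corollaries and examples}

\begin{proof}[Proof of Corollary \ref{analytic}]
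For any smooth structure, (c) implies (d) by passing to the limit. Conversely, assume (d). It suffices to verify (c) when $E$ is a closed ball in an analytic chart. The set
\[
\{(r,\fh(x,r)):x\in E,\ 0<r\le1\}
\]
is the projection of a relatively compact semianalytic set, so its closure $\mathcal S$ is compact and subanalytic. Consider the product of $\mathcal S$ with the closed unit balls of $\fg_1$ and $\fg$. By (d), the function $\dist([A,B],\fh)$ vanishes there wherever $r+|D|_\fh+|A|_\fh+|B|_\fh$ does. Theorem \ref{loj} gives (c), even with a power of $\eps$ on the right.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
A graded limit that is an ideal with Heisenberg quotient violates (d), and hence (c). Conversely, let $n\le3$ and take data as in (c) with $\eps$ small. As in the proof of necessity, approximate them within $C\eps^\gamma$ by $(\fh,A',B')$, where $A'$ and $B'$ lie in the normalizer $\fn$ of the graded subalgebra $\fh$. If $[A',B']\in\fh$, the bound in (c) holds. Otherwise $\fn/\fh$ is nilpotent and nonabelian, of dimension at most $n$. This forces $n=3$, $\fn=\fg$, and $\fg/\fh$ to be the Heisenberg algebra.

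The graded ideals with Heisenberg quotient are exactly those whose quotient has two layers, of dimensions $2$ and $1$. They form a compact set. So if the second case occurs for arbitrarily small $\eps$, one of them is a limit.
\end{proof}

If $M=\R^n$ and the fields are homogeneous under a family of expanding dilations, then all balls about the origin are similar. In that case (a) gives an embedding of the whole space, by the Arzel\`a--Ascoli theorem. This applies in particular to the Grushin plane.

\begin{example}\label{ex1}
On $\R^4$ take the fields
\[
\partial_x,\qquad\partial_u,\qquad u(\partial_y+x\partial_z),\qquad u^2\partial_z .
\]
The structure is Riemannian off $\{u=0\}$, and it is homogeneous when $x,u,y,z$ have weights $1,1,2,3$. So $\fh=\fh(0,r)$ is independent of $r$ and is a graded limit. It consists of the elements whose fields vanish on $\{u=0\}$. The elements $e_1$ and $[e_2,e_3]$ give the fields $\partial_x$ and $\partial_y+x\partial_z$, which are tangent to $\{u=0\}$. Hence they normalize $\fh$. Their bracket gives $\partial_z$, so (d) fails. The space does not embed into Hilbert space.

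On the other hand, the following maps are similarities: the dilations, the translations in $y$ and $z$, the reflection in $u$, and $(x,u,y,z)\mapsto(x+t,u,y,z+ty)$. They generate a group that is transitive on $\{u=0\}$ and on its complement. So every tangent cone, even with moving base point, is either Euclidean $\R^4$ or the space itself. None is a nonabelian Carnot group.
\end{example}

\begin{example}\label{ex2}
Let $a>0$ and $\phi(t)=\exp(-|t|^{-a})$. On $\R^4$ take the fields
\[
\partial_t,\qquad\partial_y+t^2\partial_z,\qquad\partial_u,\qquad u\partial_z,\qquad\phi(t)\partial_z ,
\]
with $s=2$. We claim that (a) holds if and only if $a\le1$. Write $A=\sum A^ie_i+\sum_{i<j}A^{ij}[e_i,e_j]$ and $\zeta(A)=2tA^{12}+\phi'A^{15}+A^{34}$. Then
\[
\fh=\fh(x,r)=\big\{A^1=A^2=A^3=0,\ \ \tfrac urA^4+\tfrac\phi rA^5+\zeta(A)=0\big\}.
\]
Put $\mu=|(u,\phi)|/r$. On compact sets, $|D|_\fh\approx\min(\mu,1/\mu)$. If $1/\mu\lesssim\eps$, then $\dist([A,B],\fh)\lesssim\eps$. If $\mu\lesssim\eps$, then $|t|\lesssim(\log1/\eps)^{-1/a}$, and up to errors $O(\mu)$ we have
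\[
|A|_\fh\approx|A^3|+|\phi'A^1|,\qquad\dist([A,B],\fh)\approx|\zeta([A,B])| .
\]
Under the hypotheses of (c), therefore, $\zeta([A,B])=2t(A^1B^2-A^2B^1)+O(\eps)$. So (c) holds when $a\le1$. When $a>1$, it fails as $t\to0$ for $u=0$, $r=\phi^{1/2}$, $\eps=C\phi^{1/2}$, $A=e_1$ and $B=e_2$.

The formula for $\fh$ also shows that the set of limits does not depend on $a$. Thus (d) is not sufficient for smooth structures. For $1<a\le2$ only the second bound in (c) fails, so it cannot be omitted.
\end{example}

\begin{remark}
Our proof does not optimize the target dimension, and it uses the smoothness of the fields. It therefore does not replace the sharp dimensions found in \cite{Wu,RV}, or the results of \cite{RV,Romney,Wu2} for nonsmooth weights. We do not know the least Euclidean dimension for a general structure satisfying (c).
\end{remark}

\end{document}
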